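\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CLA}[THM]{Claim}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}

\newcommand{\D}{\Delta}
\newcommand{\phibar}{\overline{\varphi}}

\begin{document}

\title{The Goldberg--Seymour Bound in Linear Time\\ for Multigraphs of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a multigraph with $n$ vertices, $m$ edges, maximum degree $\D$ and density $\Gamma$. Jing gave an algorithm that colors the edges of $G$ with $\max\{\D+1,\Gamma\}$ colors in time $mn\D^{O(1)}$. We remove the factor $n$: a randomized algorithm finds such a coloring in expected time $O(\D^{21}m)$. Thus multigraphs of bounded degree can be colored with at most one color more than the optimum in linear time. The same algorithm maintains the coloring under edge insertions and deletions in amortized time independent of $n$. It also shows that any partial coloring can be extended to one more edge by recoloring within distance $O(\D^{13}\log n)$ of that edge, which is optimal in $n$. The Goldberg--Seymour theorem is not assumed; a short proof of it is part of the argument.
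\end{abstract}

\section{Introduction}

Let $G$ be a loopless multigraph with $n$ vertices, $m$ edges and maximum degree $\D$. Its {\bf chromatic index} $\chi'(G)$ is the least number of matchings into which $E(G)$ can be partitioned. Vizing~\cite{Vizing} proved that $\chi'(G)\le\D+\mu$, where $\mu$ is the largest edge multiplicity. Besides $\D$, a lower bound for $\chi'(G)$ is the {\bf density}
\[
\Gamma=\Gamma(G)=\max_{S\subseteq V(G),\ |S|\ge2}\left\lceil\frac{|E(G[S])|}{\lfloor |S|/2\rfloor}\right\rceil .
\]
Goldberg~\cite{Goldberg} and Seymour~\cite{Seymour}, among others, conjectured that $\chi'(G)\le\max\{\D+1,\Gamma\}$, and Chen, Jing and Zang~\cite{CJZ} proved it. Computing $\chi'(G)$ is NP-hard already for $\D=3$~\cite{Holyer}, so this number of colors is the natural target for an efficient algorithm.

Hochbaum, Nishizeki and Shmoys~\cite{HNS} conjectured that the target can be reached in polynomial time. Jing~\cite{Jing} confirmed this with running time $O(m(n+\D)\D^6)$, or $O(m(n+\D)\D^5)$ if the number of colors is given. Chen, Hao, Yu and Zang~\cite{CHYZ} described a related algorithm with running time $O(n^5m^3)$. These bounds are at least quadratic even for constant $\D$. Faster algorithms are known for weaker guarantees. For constant $\D$, Bernshteyn and Dhawan~\cite{BD} color simple graphs with $\D+1$ colors in linear time, and Dhawan~\cite{Dhawan} does the same for multigraphs with $\D+\mu$ or $\lfloor3\D/2\rfloor$ colors. Assadi et al.~\cite{Assadi} obtain $\D+\mu$ colors in near-linear time for all $\D$. On multigraphs, even the smaller of these two numbers can exceed $\chi'(G)$ by $\lfloor\D/2\rfloor$.

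We show that the full Goldberg--Seymour bound can be attained with linear dependence on the size of the graph. The input is a list of edges, and isolated vertices are ignored.

\begin{THM}\label{main}
There is a randomized algorithm that always returns a proper edge coloring of a given multigraph with $\max\{\D+1,\Gamma\}$ colors. Its running time is $O(\D^{21}m)$, both in expectation and with probability at least $1-2^{-m}$. It does not need to know $\Gamma$, and if it uses more than $\D+1$ colors, it also returns a vertex set whose density proves that the coloring is optimal.
\end{THM}

The algorithm treats the edges one at a time, in any order, and it works near the edge being colored. This gives two further results.

\begin{THM}\label{dynamic}
Fix a sequence of $U$ edge insertions and deletions that starts from the edgeless graph on $n$ vertices and keeps $\max\{\D+1,\Gamma\}\le k$. After $O(nk)$ initialization, a proper $k$-edge-coloring can be maintained in total expected time $O(k^{21}U)$.
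\end{THM}

\begin{THM}\label{local}
Let $k\ge\max\{\D+1,\Gamma\}$, and let $e$ be an uncolored edge in a proper partial $k$-edge-coloring of $G$. Then $e$ can be colored as well, changing colors only on edges within distance $O(\D^{13}\log n)$ of $e$.
\end{THM}

By a construction of Chang, He, Li, Pettie and Uitto~\cite{CHLPU}, the factor $\log n$ in Theorem~\ref{local} is necessary even for simple graphs. A rounding argument shows that the running time is also linear when $m$ is at least a fixed power of $n$.

\begin{COR}\label{all}
For some absolute constant $c$, a proper edge coloring with $\max\{\D+1,\Gamma\}$ colors can be found in expected time $O(m+n\min\{n,\D\}^c)$.
\end{COR}

The factor $n$ in Jing's bound is the length of a Kempe chain. Two difficulties arise in removing it.
\begin{enumerate}
\item Coloring one edge takes many dependent Kempe changes. Cutting a long chain disturbs other chains, and the extended Tashkinov trees of~\cite{Jing} depend on where certain chains end.
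\item For simple graphs, chains are shortened by multi-step Vizing chains~\cite{GP,Bernshteyn,Christiansen,BD}, in which a fan leads from one chain to the next. With only $\D+1$ colors, a multigraph need not have a suitable fan.
\end{enumerate}

For the first difficulty, we give a proof of the Goldberg--Seymour theorem that relies at each moment on only $\D^{O(1)}$ vertices and tolerates recoloring elsewhere. It builds on the methods of Kierstead~\cite{Kierstead} and Tashkinov~\cite{Tashkinov}. Growth along two-colored ears appears in~\cite{AM,Jing,CHYZ}, the reservation of two colors for each ear color comes from~\cite{CJ,CJZ}, and Claim~\ref{pull} adapts the recursive recoloring of~\cite[Lemma~4.5]{Jing}. What shortens the proof is that we take no Tashkinov closure between consecutive ears. The resulting structure survives a change of the color missing at one of its vertices.

For the second difficulty, we move a missing color along a random stretch of the long chain until one of its edges can be recolored, and we recurse when this meets another long chain. Random cutting with backtracking follows~\cite{BD}, and the analysis is by Moser's entropy compression~\cite{Moser}. Our failed attempts are never undone, so we compress the whole execution at once.

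\section{Notation and terminology}

Throughout, $K\ge k\ge\D+1$. A {\bf coloring} $\varphi$ is a proper coloring of some of the edges with colors from $[k]=\{1,\dots,k\}$. The set of colors {\bf missing} at a vertex $v$ is denoted by $\phibar(v)$, and $\phibar(X)=\bigcup_{v\in X}\phibar(v)$. A pair $(v,a)$ with $a\in\phibar(v)$ is a {\bf hole} of color $a$. Every vertex has a hole, and each end of an uncolored edge has at least two. A vertex set is {\bf elementary} if its holes have distinct colors; it then has at most $k$ vertices. A set $S$ of odd size is {\bf overfull} if $|E(G[S])|>k(|S|-1)/2$. Such a set proves that $\Gamma>k$.

An {\bf $(a,b)$-path} is a path component of the spanning subgraph formed by the edges colored $a$ or $b$. It has exactly two holes with colors in $\{a,b\}$, its {\bf end holes}; they are at the same vertex if the path has no edge. To {\bf flip} the path is to interchange $a$ and $b$ on its edges. This affects no other hole. A path {\bf meets} a set if they share a vertex, and {\bf avoids} it otherwise.

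\begin{DEF}\label{trace}
Let $W$ be a vertex set, let $(v,a)$ be a hole with $v\in W$, and let $b\ne a$. To {\bf trace} the $(a,b)$-path from $v$, {\bf protecting} $W$, is to replace $\varphi$ by a coloring of the same edges such that:
\begin{itemize}
\item[(T1)] every edge with an end in $W$ keeps its color;
\item[(T2)] either $\varphi$ is unchanged, or the new $(a,b)$-path from $v$ ends outside $W$;
\item[(T3)] the new $(a,b)$-path from $v$ has $O(K^6|W|)$ vertices.
\end{itemize}
\end{DEF}

Tracing is implemented in Section~\ref{sec:trace}. Until then we use only (T1)--(T3), and we use (T3) only to bound sizes and running times. The symbol $\varphi$ always denotes the current coloring.

\section{Cores}\label{sec:cores}

Let $e$ be an uncolored edge with ends $x$ and $y$. An {\bf $(\alpha,\delta)$-ear} of a set $S$ is a path, colored alternately $\alpha$ and $\delta$, that has at least one inner vertex and meets $S$ exactly in its two ends.

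\begin{DEF}
A {\bf core of rank $r\ge0$} consists of distinct colors $\alpha\in\phibar(x)$ and $\beta\in\phibar(y)$, sets $\{x,y\}=S_0\subset\dots\subset S_r$, and paths $Q_1,\dots,Q_r$, where $Q_j$ is an $(\alpha,\delta_j)$-ear of $S_{j-1}$, $S_j=S_{j-1}\cup V(Q_j)$, and $\delta_1=\beta$. The edges of these ears are the {\bf core edges}, and their colors are the {\bf core colors}. We refer to the core by its vertex set $S=S_r$.
\end{DEF}

For $j\ge1$, the core edges of color $\alpha$ inside $S_j$ form a perfect matching of $S_j\setminus\{x\}$. Indeed, this holds for $j=1$, and it forces the next ear to begin and end with a color other than $\alpha$. Hence
\begin{equation}\label{size}
|S_j|\text{ is odd and }|S_j|\ge2j+1\qquad(1\le j\le r).
\end{equation}
The definition involves no holes except $(x,\alpha)$ and $(y,\beta)$. If $S$ is elementary, then each of its vertices misses a color outside $\{\alpha,\beta\}$. All our cores will have $|S|\le7k$, and hence rank $O(k)$.

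A {\bf tree} over $S$ is a sequence $T=(e_1,v_1,\dots,e_p,v_p)$, with $p\ge0$, in which $v_1,\dots,v_p$ are distinct vertices outside $S$ and $e_i$ is a colored edge joining $v_i$ to $T_{i-1}=S\cup\{v_1,\dots,v_{i-1}\}$. We write $T_i$ both for a prefix and for its vertex set. A {\bf base} is a set $B\subseteq\phibar(S)$ with $\alpha\in B$ and $|B|\le3$. Put
\[
B(T)=B\cup\phibar(T\setminus S).
\]
We call $T$ a {\bf $B$-tree} if $\varphi(e_i)\in B(T_{i-1})$ for all $i$. It is {\bf closed} if no edge leaving $T$ has a color in $B(T)$. A {\bf witness} is a non-elementary $B$-tree, for some base $B$. We always replace a witness by its shortest non-elementary prefix, so that $p\le k$. To {\bf close} a $B$-tree is to extend it edge by edge until it is a witness or is closed.

A {\bf fork} from a set $X$ consists of two edge-disjoint paths that start in $X$ and end outside $X$, together with two distinct holes, one at the last vertex of each path. The colors of the fork are those of its edges and of these two holes.

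\begin{DEF}
An {\bf obstacle} for an elementary core $S$ is one of the following, with $O(K^7)$ vertices.
\begin{itemize}
\item[(O1)] A $(\gamma,\delta)$-path $P$ that meets $S$, where $\gamma\in\phibar(S)$ and the hole of color $\gamma$ in $S$ is not an end hole of $P$.
\item[(O2)] A fork from $S$ with colors in $\{\alpha,\beta,\delta\}$, for some color $\delta$.
\item[(O3)] An $(\alpha,\delta)$-ear $Q$ of $S$, together with a $(\gamma,\alpha)$-path or $(\gamma,\delta)$-path $P$ that meets $Q$ and avoids $S$, where $\gamma\in\phibar(S)\setminus\{\alpha,\delta\}$.
\end{itemize}
\end{DEF}

We change the coloring only by {\bf operations}. Each operation has a {\bf support} $W$, where $x\in W$ and $G[W]$ is connected, and is of one of four kinds: tracing a path while protecting $W$; flipping a path with an end in $W$; coloring or uncoloring an edge of $G[W]$; or interchanging on $G[W]$ two colors that appear on no edge leaving $W$. An operation is {\bf small} if $|W|=O(K)$ and {\bf large} if $|W|=O(K^7)$.

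\begin{LEM}\label{grow}
If $\{x,y\}$ is elementary, then with $O(1)$ small operations we can find an overfull set, or a core with $|S|\le7k$ together with a witness or an obstacle.
\end{LEM}

\begin{LEM}\label{obstacle}
Given an obstacle for a core, with $O(K)$ large operations we can obtain a witness for a core with the same sets $S_0,\dots,S_r$.
\end{LEM}

\begin{LEM}\label{descend}
Given a witness for a core of rank $r$, with $O(K^3)$ small operations we can color $e$ if $r=0$, and obtain a witness or an obstacle for the core $S_{r-1}$ if $r\ge1$.
\end{LEM}

At the end of each lemma, the colored edges other than $e$ are the same as at the start. The lemmas are proved in Sections~\ref{sec:obs} and~\ref{sec:elem}.

\begin{THM}\label{tech}
Given a coloring and an uncolored edge $e$, we can either add $e$ to the colored edges or find an overfull set, using $O(K^4)$ small and $O(K^2)$ large operations. Apart from tracing, this takes time $O(K^{15})$ and changes only edges within distance $O(K^{13})$ of $e$.
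\end{THM}

\begin{proof}
If $\{x,y\}$ is not elementary, color $e$. Otherwise apply Lemma~\ref{grow}, and then Lemmas~\ref{obstacle} and~\ref{descend} at most once for each of the $O(K)$ ranks. In their proofs, every flipped path is a single edge or part of a path produced by tracing. By (T3), the total size of all paths and supports is $O(K^4\cdot K^7+K^2\cdot K^{13})$, and each has size $O(K^{13})$. We keep a table giving the edge of each color at each vertex. The remaining work consists of scanning this table on cores and trees of size $O(K)$, and takes time $O(K^5)$.
\end{proof}

\begin{THM}\label{cost}
Tracing has a randomized implementation with the following properties.
\begin{itemize}
\item[(a)] A trace from $v$ protecting $W$ changes only edges within distance $O(K^6|W|+K^{10}\log n)$ of $v$.
\item[(b)] From any coloring, the procedure of Theorem~\ref{tech} terminates with probability $1$.
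\item[(c)] Fix a sequence of $U$ insertions and deletions, starting from the edgeless graph. Apply Theorem~\ref{tech} to each inserted edge; if it finds an overfull set, increase $k$ by one and give the edge the new color. Suppose that $\D+1\le k\le K$ throughout. Then, after $O(nK)$ initialization, the total time is $O(K^{21}U)$ in expectation and with probability at least $1-2^{-U}$.
\end{itemize}
\end{THM}

Theorem~\ref{cost} is proved in Section~\ref{sec:trace}. We now deduce the results of the introduction.

\begin{proof}[Proof of Theorems~\ref{main}, \ref{dynamic} and~\ref{local}]
For Theorem~\ref{main}, insert the edges one by one as in Theorem~\ref{cost}(c), with $K=2\D$ and initially $k=\D+1$. The value of $k$ increases only when $\Gamma>k$, so $k\le\max\{\D+1,\Gamma\}\le2\D$ throughout. If it ever increases, the last overfull set proves that the final value is optimal. For Theorem~\ref{dynamic}, take $K=k$; no overfull set exists. Theorem~\ref{local} is trivial for $k\ge2\D$. Otherwise take $K=k$ and any terminating run, and use Theorems~\ref{tech} and~\ref{cost}(a).
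\end{proof}

\begin{proof}[Proof of Corollary~\ref{all}]
If $\D\le n$, use Theorem~\ref{main}. It therefore suffices to achieve time $O(m)+n^{O(1)}$. Let $k=\max\{\D+1,\Gamma\}$, and obtain $G'$ by attaching a pendant edge at every vertex. Then $G'$ is $k$-edge-colorable, and its underlying simple graph has at most $n^2$ edges.

Weighted fractional edge coloring is solvable in polynomial time; see~\cite[Chapter~28]{Schrijver}. That is, in time polynomial in $n$ and $\log m$ we find matchings $M_i$ of this simple graph and weights $\lambda_i>0$ of minimum sum such that each edge is covered with total weight equal to its multiplicity. Passing to a basic solution, we have at most $n^2$ matchings. Clearly $\sum\lambda_i\le k$.

Use $z_i=\lceil\lambda_i\rceil-1$ copies of $M_i$ as color classes. These contain no pendant edge, since a matching with a pendant edge has $\lambda_i\le1$. The rest of $G'$ has a fractional coloring of weight $\omega=\sum(\lambda_i-z_i)\le n^2$. So the uncolored part $H$ of $G$ satisfies
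\[
\max\{\D(H)+1,\Gamma(H)\}\le\lceil\omega\rceil\le k-\sum z_i .
\]
Theorem~\ref{main} colors $H$ in expected time $n^{O(1)}$. Finally, a polynomial in $n$ and $\log m$ is at most $O(m)+n^{O(1)}$.
\end{proof}

\section{Proofs of Lemmas~\ref{grow} and~\ref{obstacle}}\label{sec:obs}

\begin{proof}[Proof of Lemma~\ref{grow}]
Start with a core of rank $0$ and repeat the following. If the current core $S$ is not elementary, the empty tree is a witness. So let $S$ be elementary, and hence $|S|\le k$.

Suppose that $r\ge1$ and no color appears on two edges leaving $S$. Then the edges of any one color in $G[S]$ cover all but at most two vertices of $S$. Since $|S|$ is odd, they cover all but one. Counting $e$ as well, we see that $S$ is overfull.

Otherwise, if $r\ge1$, select two edges of the same color $\delta$ leaving $S$; note that $\delta\ne\alpha$. If $r=0$, put $\delta=\beta$ and select only the edge of color $\beta$ at $x$. From each selected edge follow the colors $\delta,\alpha,\delta,\dots$ away from $S$ for at most $6k$ edges. If a walk returns to $S$, add this ear to the core and repeat. If none does, call the first $3k$ edges of each walk, or the whole walk if it stops earlier, a {\bf spoke}.

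If $\delta\in\phibar(S)$, a spoke is an $\{\alpha,\delta\}$-tree. It has more than $k$ vertices or ends at a hole of color $\alpha$ or $\delta$, so it is a witness.

Let $\delta\notin\phibar(S)$. Then there are two spokes. They are disjoint, since otherwise they would lie on an ear with at most $6k$ edges. On each spoke in turn we find a hole outside $S$ with color in $\{\alpha,\beta,\delta\}$, which gives (O2). If the spoke has no such hole, it has $3k$ vertices outside $S$, and three of them miss a common color $c\notin\{\alpha,\beta,\delta\}$. Protecting $S$ and both spokes, trace the $(c,\beta)$-paths from these three vertices, until we find a path that ends neither at $(y,\beta)$ nor at a hole already chosen on the other spoke. By (T2), one of the three attempts succeeds. If this path meets $S$, it is an obstacle (O1). Otherwise flip it. This creates the required hole and preserves the core, the spokes and the earlier hole.
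\end{proof}

For Lemma~\ref{obstacle} we use the following notion. A {\bf configuration} consists of
\begin{itemize}
\item an elementary $B$-tree $X$ and colors $\pi\in B(X)$ and $\delta\notin\phibar(X)$;
\item a fork from $X$, with $O(K^7)$ vertices and with colors in $B(X)\cup\{\delta\}$;
\item a terminal segment $R$ of a $(\pi,\delta)$-path, having at least one edge and meeting $X$ exactly in its first vertex $u$,
\end{itemize}
such that at least one of the following holds:
\begin{itemize}
\item[(C1)] $u$ misses a color $c\in B(X)\setminus\{\alpha,\beta,\pi\}$ that appears on no edge of the sequence $X$ and on no edge of the fork;
\item[(C2)] every edge of color $\delta$ in the fork lies on $R$.
\end{itemize}
The color $c$ in (C1) is allowed to appear on core edges.

\begin{CLA}\label{pull}
From a configuration we obtain a witness with $O(K)$ large operations, without recoloring a core edge or changing the holes $(x,\alpha)$ and $(y,\beta)$.
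\end{CLA}

\begin{proof}
Close $X$ to a $B$-tree $T$. We may assume that $T$ is elementary and closed. If $\delta\in\phibar(T)$, then $\delta\in B(T)$, so the whole fork lies in $T$. Its two holes lie in $T\setminus X$, so neither has its color in $B(X)$. Thus both have color $\delta$, which is impossible. Therefore $\delta\notin\phibar(T)$. It follows that both holes of the fork, and the last vertex of $R$, lie outside $T$.

Let $v$ be the last vertex of $R$ in $T$, and let $g$ be the next edge of $R$, with other end $z$. Since $T$ is closed, $\varphi(g)=\delta$. Each path of the fork also leaves $T$ by an edge of color $\delta$, and these two edges have different ends in $T$. Under (C2) both lie on $R$, and so $v\ne u$.

If $v\ne u$, let $X'$ be the prefix of $T$ ending at $v$, and choose any $c\in\phibar(v)$. Then $X'$ properly contains $X$, and $c\notin\phibar(X)\cup\{\delta\}$. If $v=u$, let $X'=X$ and take $c$ from (C1). In both cases $c\in B(T)\setminus\{\alpha,\beta,\pi,\delta\}$, and $c$ appears on no edge of the sequence $X'$ or of the fork.

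Let $W$ consist of $T$, $z$ and the vertices of the fork. Perform the following.
\begin{enumerate}
\item Uncolor $g$ and flip the part of $R$ starting at $z$. Now $z$ misses $\pi$.
\item Trace the $(\pi,c)$-path from $z$, protecting $W$, and flip it. This path avoids $T$, because no edge of color $\pi$ or $c$ leaves $T$.
\item Give $g$ the color $c$.
\end{enumerate}
Let $R'$ be $g$ followed by the path flipped in the second step. No edge of $G[T]$ has changed, and the only change of holes in $T$ is that $v$ misses $\delta$ in place of $c$. Put $B'=(B\setminus\{c\})\cup\{\delta\}$ if $v\in S$, and $B'=B$ otherwise. Then $X'$ is an elementary $B'$-tree, $\pi\in B'(X')$, and $c\notin\phibar(X')$.

The old set $B(X)\cup\{\delta,c\}$ is contained in $B'(X')\cup\{c\}$. By (T1), edges incident with $W$ have changed only among the colors $\pi,\delta,c$. Hence the edges of the fork still have colors in this old set, and each vertex of $W$ misses as many of its colors as before. So the same two paths form a fork from $X'$ with colors in $B'(X')\cup\{c\}$. All its edges of color $c$ lie on $R'$. We have obtained a configuration satisfying (C2), with $X',B',c,R'$ in place of $X,B,\delta,R$.

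Repeat. Every round after the first enlarges the elementary set $X$, so a witness appears within $k+1$ rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{obstacle}]
For (O2), put $\gamma=\beta$. Suppose first that $\delta\in\phibar(S)$, and close $S$ with base $\{\alpha,\gamma,\delta\}$. A closed tree would contain the whole obstacle. For (O1) it would then have three holes with colors in $\{\gamma,\delta\}$. For (O2) and (O3) it would have a hole outside $S$ whose color is missing in $S$. So we obtain a witness.

Now let $\delta\notin\phibar(S)$. In each case we find a witness or a configuration satisfying (C1), and apply Claim~\ref{pull}.

\medskip\noindent{\bf Case (O1).} Both ends of $P$ lie outside $S$. Orient $P$, let $u$ be its last vertex in $S$, and choose $c\in\phibar(u)\setminus\{\alpha,\beta\}$. Since $u$ is an inner vertex of $P$, we have $c\notin\{\gamma,\delta\}$. Take the empty tree $X=S$ with $B=\{\alpha,\gamma,c\}$ and $\pi=\gamma$. The two parts of $P$ starting at $u$ form the fork, and the forward part is $R$.

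\medskip\noindent{\bf Case (O2).} Trace the $(\alpha,\delta)$-path from $x$, protecting $S$ and the fork. It ends outside $S$. Let $u$ be its last vertex in $S$, let $R$ be its part starting at $u$, and choose $c\in\phibar(u)\setminus\{\alpha,\beta\}$. Take $X=S$, $B=\{\alpha,\beta,c\}$ and $\pi=\alpha$.

\medskip\noindent{\bf Case (O3).} Close $S$ with base $B=\{\alpha,\beta,\gamma\}$. We may assume that the resulting tree $T$ is elementary and closed.

Suppose that $P$ meets $T$. It cannot lie in $T$, since its end holes and the hole of color $\gamma$ in $S$ are three holes in two colors. Hence $P$ is a $(\gamma,\delta)$-path, $\delta\notin\phibar(T)$, and both ends of $P$ lie outside $T$. Orient $P$, let $u$ be its last vertex in $T$, and let $X$ be the prefix of $T$ ending at $u$. Define $\pi$, the fork and $R$ as in Case (O1). Any $c\in\phibar(u)$ satisfies (C1).

Suppose that $P$ avoids $T$. If $\gamma\ne\beta$, interchange $\beta$ and $\gamma$ on $G[T]$. This changes neither $P$ nor $Q$, and $S$ remains an elementary core, with $\gamma$ now in the role of $\beta$. Walk from each end of $P$ to the first vertex of $Q$, and continue the two walks along $Q$ to its two ends without sharing an edge. Reversed, these walks form a fork from $S$ with colors in $\{\alpha,\gamma,\delta\}$. We are in Case (O2).
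\end{proof}

\section{Elementariness}\label{sec:elem}

In this section we prove Lemma~\ref{descend}. Let $T=(e_1,v_1,\dots,e_p,v_p)$ be the witness. Every trace protects the vertex set of the current tree, so all operations are small and every traced path has $O(K^7)$ vertices.

For $r\ge1$, put $S^-=S_{r-1}$. If $S^-$ is not elementary we are done, so assume that it is, and put
\[
\Sigma=\phibar(S^-)\setminus\{\alpha,\delta_r\}.
\]
For $r=0$, put $S^-=\Sigma=\emptyset$. A color is {\bf wild} if it is a core color outside $\Sigma$, and {\bf tame} otherwise. A pair of colors is {\bf safe} if it meets $\Sigma$ or consists of two tame colors.

\subsection{Basic properties}

\begin{CLA}\label{guard}
Let $P$ be a traced $(a,b)$-path.
\begin{itemize}
\item[(i)] If $a\in\Sigma$ and the hole of color $a$ in $S^-$ is not an end hole of $P$, then either we have an obstacle for $S^-$, or $P$ avoids $S^-$ and contains no core edge.
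\item[(ii)] If $a$ and $b$ are tame and outside $\Sigma$, then $P$ has no end in $S^-$ and contains no core edge.
\end{itemize}
\end{CLA}

\begin{proof}
In (i), if $P$ meets $S^-$ we have (O1). If it avoids $S^-$ and contains a core edge, this edge lies on $Q_r$. Then $b\in\{\alpha,\delta_r\}$ and we have (O3). In (ii), neither color is a core color or is missing in $S^-$.
\end{proof}

We stop as soon as an obstacle for $S^-$ appears, and do not mention this outcome again. Thus flipping a path as in Claim~\ref{guard} preserves the core edges and the holes of $S^-$.

\begin{CLA}\label{bottom}
If $S$ is not elementary, then $O(1)$ operations complete the proof of Lemma~\ref{descend}.
\end{CLA}

\begin{proof}
For $r=0$, color $e$. For $r\ge1$, some inner vertex $q$ of $Q_r$ misses a color $c$ that is also missing at another vertex $q'\in S$. Note that $c\notin\{\alpha,\delta_r\}$. If $c\notin\Sigma$, then $q'$ is also an inner vertex of $Q_r$. In this case choose $\gamma\in\Sigma$, which is possible since $|\phibar(S^-)|\ge4$. Trace the $(c,\gamma)$-path from $q$; if it ends at the hole of color $\gamma$ in $S^-$, trace from $q'$ instead. By (T2) and Claim~\ref{guard}, we may flip the last path traced.

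So in all cases we reach an inner vertex of $Q_r$ missing a color $\gamma\in\Sigma$. Trace the $(\gamma,\alpha)$-path from this vertex. If it avoids $S^-$, we have (O3). Otherwise we have (O1), because at least one of the two holes of colors $\alpha$ and $\gamma$ in $S^-$ is not an end hole of the path.
\end{proof}

From now on $p\ge1$ and $T_{p-1}$ is elementary. We assign to each color $c$ a nonempty set $\Lambda(c)$ of tame colors. For tame $c$, let $\Lambda(c)=\{c\}$; for $r=0$ this covers all colors.

For $r\ge1$, choose a pair $\Lambda_0$ with $B\cap\Sigma\subseteq\Lambda_0\subseteq\Sigma$. Put $\Lambda(c)=\Lambda_0$ for wild $c\in\phibar(S^-)$. For the wild colors $c\notin\phibar(S^-)$, choose pairwise disjoint pairs $\Lambda(c)\subseteq\Sigma\setminus\Lambda_0$. There are enough colors for this. The wild colors outside $\phibar(S^-)$ are among $\delta_2,\dots,\delta_r$. If $r=1$, there are none, and $|\Sigma|\ge2$. If $r\ge2$, then $|\phibar(S^-)|\ge|S^-|+2\ge2r+1$ by~\eqref{size}. When $\delta_r\notin\phibar(S^-)$ we need at most $2r$ colors and $|\Sigma|\ge2r$. Otherwise we need at most $2r-2$ and $|\Sigma|\ge2r-1$.

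These sets stay fixed. For a tree $T$, put
\[
A_i=\phibar(T_i)\setminus\bigcup\{\Lambda(c):\ c\text{ is wild and }c\notin\phibar(T_i)\}.
\]
Call $T$ {\bf admissible} if it is not elementary, all its proper prefixes are elementary, and $\varphi(e_i)\in A_{i-1}$ for all $i$. The given witness is admissible, since $B\cap\Sigma\subseteq\Lambda_0$ and none of $v_1,\dots,v_{p-1}$ misses a color of $\Sigma$. The base $B$ plays no further role.

The {\bf trunk length} of $T$ is the least $t\ge0$ such that $e_{i+1}$ is incident with $v_i$ whenever $t<i<p$. We compare admissible trees lexicographically by $(t,p)$. Passing to a prefix does not increase $t$. We shall obtain a smaller admissible tree with $O(K)$ operations. Since $t,p\le k$, after $O(K^2)$ such steps we have $p=0$, and Claim~\ref{bottom} finishes the proof.

For $i<p$, call a color {\bf $i$-free} if it lies in $A_i$ and appears on none of $e_1,\dots,e_i$. Two facts will be used.
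\begin{itemize}
\item[(F1)] For $1\le i<p$, the set $A_i\setminus A_{i-1}$ is the union of the sets $\{c\}\cup\Lambda(c)$ over $c\in\phibar(v_i)$. All its colors are $i$-free.
\item[(F2)] For $0\le i<p$, the set $A_i$ contains at least $i+3$ tame colors.
\end{itemize}
The first is immediate from the definitions. For $r=0$, the second follows from $|\phibar(T_i)|\ge i+4$. For $r\ge1$, choose a missing color $c$ at each of the at least $i+1$ vertices of $T_i\setminus S^-$. The corresponding sets $\Lambda(c)$, together with $\Lambda_0$, are disjoint subsets of $A_i$.

Write $w=v_p$.

\begin{CLA}\label{exchange}
Let $\{a,b\}$ be safe, with $a\in\phibar(w)$. Suppose that both colors are $i$-free for some $i<p$, or that $i=p-1$ and both lie in $\phibar(T_i)$ and appear on no edge of the sequence $T$. With $O(1)$ operations we can either obtain a smaller admissible tree, or trace and flip the $(a,b)$-path from $w$ while preserving the core, the holes of $T_{p-1}$ and admissibility. In the latter case, the path avoids $S^-$ if $\{a,b\}$ meets $\Sigma$.
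\end{CLA}

\begin{proof}
Let $h$ and $h'$ be the two holes of $T_i$ with colors in $\{a,b\}$. Name them so that $h$ is no later than $h'$ in the order $S^-,\,S\setminus S^-,\,v_1,v_2,\dots$, and so that the color of $h$ lies in $\Sigma$ if the pair meets $\Sigma$. Trace the $(a,b)$-path from $h'$.

If its other end hole is not $h$, flip it, using Claim~\ref{guard}. This changes none of $e_1,\dots,e_i$, and in $T_i$ it changes only the hole $h'$, which takes the color of $h$. The shortest prefix containing the vertex of $h'$ is now a smaller admissible tree.

If its other end hole is $h$, then by (T2) nothing has changed. Trace the $(a,b)$-path from $w$. By (T2) again, it does not end in $T_{p-1}$, so Claim~\ref{guard} applies. Flip it. An edge $e_j$ can change only if $j>i$ and $a,b\in A_i\subseteq A_{j-1}$. Hence $T$ remains admissible.
\end{proof}

We write $a\to b$ for an application of Claim~\ref{exchange}, and call $i$ its {\bf index}. If $a=b$, nothing is done. We may always assume the second outcome, after which $w$ misses $b$. By (T1), tree edges with other colors are unchanged.

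If $t=0$, let $v_0$ be the end of $e_1$ in $S$.

\begin{CLA}\label{tail}
Suppose that $t<j<p$, or that $j=t=0$ and $v_0\notin S^-$. If $w$ misses a tame $j$-free color or a color of $\phibar(v_j)$, then $O(K)$ operations give a smaller admissible tree.
\end{CLA}

\begin{proof}
For $c\in\phibar(v_j)$, all colors of $\{c\}\cup\Lambda(c)$ are $j$-free. If $w$ misses a tame $j$-free color $a$, choose such a $c$ and a color $b\in\Lambda(c)$, and apply $a\to b\to c$ with index $j$. So we may assume that $w$ and $v_j$ both miss $c$.

If $j=p-1$, then $e_p$ joins these two vertices. Recolor it with $c$. Its old color, which was missing at another vertex of $T_{p-1}$, is now missing at $v_j$. So $T_{p-1}$ is a smaller admissible tree.

If $j<p-1$, note that $\varphi(e_{j+1})\ne c$, because $e_{j+1}$ is incident with $v_j$. Hence there is $b\in\Lambda(c)$ with $b\ne\varphi(e_{j+1})$. Apply $c\to b$ with index $j$. Now $w$ misses the tame $(j+1)$-free color $b$, and we continue with $j+1$.
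\end{proof}

\subsection{The reduction}

Let $a\in\phibar(w)\cap\phibar(T_{p-1})$. If $a\notin A_{p-1}$, then $a\in\Sigma$ and $a$ appears on no tree edge. By (F2), some tame $b\in A_{p-1}$ also appears on no tree edge, and we apply $a\to b$. So we may assume that $a\in A_{p-1}$. Let $j$ be least with $a\in A_j$. If $j>t$, then (F1) and Claim~\ref{tail} apply. Assume that $j\le t$.

\medskip\noindent{\bf Case 1: $t=0$.} Since $\Lambda(a)\subseteq A_0$, one application of Claim~\ref{exchange} with index $0$ lets us assume that $a$ is tame. If $v_0\notin S^-$, use Claim~\ref{tail} with $j=0$.

If $v_0\in S^-$, choose $b\in\Lambda_0\setminus\{\varphi(e_1)\}$ and apply $a\to b$ with index $0$. The flipped path avoids $S^-$, so $e_1$ keeps its color. If $p\ge2$, use Claim~\ref{tail} with $j=1$. If $p=1$, apply $b\to\varphi(e_1)$ with index $0$. The path from $w$ contains $v_0\in S^-$, so the second outcome of Claim~\ref{exchange} is impossible, and we are done.

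\medskip\noindent{\bf Case 2: $t\ge1$.} By (F2), $A_{t-1}$ has at least $t+2$ tame colors. If $j=t$, apply $a\to a'\to a''$ with index $t$, where $a'\in\Lambda(a)$ and $a''$ is a tame $t$-free color in $A_{t-1}$. So we may assume that $a\in A_{t-1}$.

Choose a tame $b\in A_{t-1}$ that appears on none of $e_1,\dots,e_{t+1}$. If $w$ does not miss $b$, trace the $(a,b)$-path $P$ from $w$. Suppose that $P$ meets $T_t$, and let $u$ be its first vertex there. Form a new tree from $T_{t-1}$ by appending $e_t,v_t$ if $u=v_t$, and then the part of $P$ from $u$ to $w$. Its shortest non-elementary prefix is admissible and has trunk length at most $t-1$. If instead $P$ avoids $T_t$, flip it. This preserves the core, the edges $e_1,\dots,e_{t+1}$, the holes of $T_{p-1}$ and admissibility. So we may assume that $w$ misses $b$.

If $p\ge t+2$, use Claim~\ref{tail} with $j=t+1$. Let $p=t+1$. By the minimality of $t$, the edge $e_p$ joins $w$ to $T_{t-1}$. Put $\theta=\varphi(e_p)$. If $\theta\in A_{t-1}$, deleting $e_t,v_t$ gives a smaller admissible tree.

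Otherwise $\theta\in A_t\setminus A_{t-1}$, so $\theta$ is $t$-free. All remaining applications of Claim~\ref{exchange} have index $t$. If $\theta$ is wild, write $\Lambda(\theta)=\{\gamma,\gamma'\}$ and apply
\[
b\to\gamma\to\theta\to\gamma'\to b .
\]
The second flip gives $e_p$ the color $\gamma$, and the other three do not affect $e_p$. So we may assume that $\theta$ is tame. Finally, choose a tame $t$-free color $b'\in A_{t-1}\setminus\{b\}$ and apply $b\to\theta\to b'$. Now $e_p$ has color $b$ and $w$ misses $b'$, so deleting $e_t,v_t$ gives a smaller admissible tree. This proves Lemma~\ref{descend}.\qed

\section{Tracing}\label{sec:trace}

\subsection{The algorithm}

Each vertex $v$ carries a {\bf mark} $\kappa(v)\in\phibar(v)$, initially its least missing color. A {\bf state} is a coloring together with the marks. When a flip changes a marked end hole, the mark changes with it. Thus a flip is an involution on states, determined by its two colors and either end of its path. When two colors are interchanged on $G[W]$, they are also interchanged in the marks of $W$. When an uncolored edge receives the mark of one of its ends, that end takes its least missing color as its new mark.

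Put
\[
C=2^{16},\qquad N=CK^{10},\qquad D=\lceil\log_2n\rceil .
\]
For a trace protecting $W$, put $N_1=CK^6|W|$ and $N_j=N$ for $j\ge2$. A path with a specified first vertex is {\bf $j$-long} if it has at least $N_j+K+2$ vertices. Its first $N_j+K+2\le2N_j$ vertices then form its {\bf $j$-segment}.

\medskip\noindent{\bf Algorithm 6.1.} If the path to be traced is not $1$-long, do nothing. Otherwise put its $1$-segment $P_1$ on a stack, and run trials at level $1$ until one succeeds. When the stack is $P_1,\dots,P_j$, a {\bf trial at level $j$} is as follows. Write $P_j=u_0u_1\dots$, and let $a,b$ be its colors.
\begin{enumerate}
\item Choose $i\in[N_j]$ uniformly at random. Take the lexicographically first pair $s<s'$ in $\{i,\dots,i+K\}$ with $\kappa(u_s)=\kappa(u_{s'})$. Call this mark $c$, and set $q=s+1$.
\item If $u_q$ misses $c$, let $F$ be the single vertex $u_q$ and go to Step~4. Otherwise let $F$ be the $(\kappa(u_q),c)$-path from $u_q$. If $F$ is not $(j+1)$-long and ends at $u_{q-1}$, flip it, increase $q$ by one, and repeat this step.
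\item If $F$ is $(j+1)$-long, push its $(j+1)$-segment and run trials at level $j+1$ until one succeeds. Then let $F$ be the resulting path from $u_q$ in the same two colors.
\item Flip $F$ if it has an edge. Recolor the edge $u_{q-1}u_q$ of $P_j$ with $c$, which is a flip of a one-edge path. Pop $P_j$. The trial has {\bf succeeded}.
\end{enumerate}
Before a flip in Step~2 we inspect $V(F)$, and before Step~4 we inspect $V(F)\cup\{u_{q-1}\}$. In the following situations the step is not performed, and trials are {\bf cancelled} instead.
\begin{itemize}
\item[(R1)] If the inspected set meets $W$, cancel the trials at levels $1,\dots,j$.
\item[(R2)] Otherwise, if it meets some $P_h$ with $h<j$, take the least such $h$ and cancel the trials at levels $h,\dots,j$.
\item[(R3)] If Step~3 would create level $D+1$, cancel the trials at levels $1,\dots,D$.
\end{itemize}
After a cancellation, pop the segments above the lowest cancelled level and start a new trial at that level. Flips already made are kept.

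\begin{LEM}\label{correct}
If Algorithm~6.1 terminates, it satisfies (T1)--(T3). It also satisfies Theorem~\ref{cost}(a), and takes time $O(N_1)$ plus $O(K^{11})$ per trial.
\end{LEM}

\begin{proof}
The vertices $u_i,\dots,u_{i+K}$ are inner vertices of $P_j$, so their marks differ from $a$ and $b$. Hence flipping $F$ does not affect the $(a,b)$-path from $u_0$. Flips at higher levels avoid all vertices of $P_j$, by (R2). So each segment keeps its colors and its initial hole until it is cut in Step~4 or popped.

Whenever Step~2 begins, $\kappa(u_{q-1})=c$. A flip in this step exchanges the marks of $u_{q-1}$ and $u_q$, and affects no holes at other vertices. Thus $q\le s'\le i+K$ throughout. In Step~4, the path $F$ does not end at $u_{q-1}$. This is clear if Step~3 was skipped. Otherwise the successful trial at level $j+1$ has cut $F$ at a vertex outside $P_j$. So after the flip of $F$, both $u_{q-1}$ and $u_q$ miss $c$, and the recoloring is proper. It leaves $u_0\dots u_{q-1}$ as an entire $(a,b)$-path.

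Together with (R1), this proves (T1)--(T3). Each segment after the first starts on the preceding one, and every flipped path has at most $2N$ vertices. So all changes lie within distance $2N_1+2ND$ of the first vertex. A trial follows $O(K)$ paths for $O(N)$ steps each. For the inspections, each vertex stores whether it lies in $W$ and the lowest segment containing it. The cost of a pop is charged to the corresponding push.
\end{proof}

\subsection{The number of trials}

\begin{LEM}\label{entropy}
In the setting of Theorem~\ref{cost}(c), the probability that at least $M$ trials are started is at most $2^{L-M}$, where $L=O(UK^9\log K)$.
\end{LEM}

\begin{proof}
Split the work inside the traces into three kinds of events. An {\bf advance} consists of Steps~1 and~2 of a trial, until Step~2 is left or the trial is cancelled. A {\bf finish} is an execution of Step~4. A {\bf cancellation} is an application of (R1), (R2) or (R3). The {\bf cursor} is the vertex $u_q$ after an advance, and the vertex $u_0$ of the same level after a finish. After a cancellation it is the first vertex of the top remaining segment.

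A {\bf run} is an execution stopped immediately after its $M$th advance. It is determined by its $M$ random choices, and its probability is the product of $1/N_j$ over its trials. We encode runs so that these choices can be recovered by working backwards from the end.

\medskip\noindent{\bf The global data.} First record the final state and cursor. At most $U$ edges and $2U$ vertices are involved, so there are $2^{O(U\log K)}$ possibilities.

Next, for each update, list its operations in the sense of Section~\ref{sec:cores}. A deletion counts as an uncoloring, and assigning a new color counts as a coloring. For each operation record its kind, its support, and the vertex or edge and the colors involved. For the coloring of an edge, also record the old marks of its ends. This suffices to undo every operation other than a trace. The updates are fixed in advance, so the graph and the vertex $x$ are known. A connected set of size $s$ containing $x$ is described by a walk around a spanning tree, so there are at most $K^{2s}$ such sets. By Theorem~\ref{tech}, the supports have total size $O(UK^9)$. Hence there are $2^{O(UK^9\log K)}$ possible lists, each with at most $J=O(UK^4)$ operations.

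Finally record the order of events as a word over six letters. One letter marks the start of an operation, one an advance, and one a finish. Each of (R1)--(R3) has its own letter, written once for every trial it cancels. A trial finishes or is cancelled at most once, so the word has length at most $2M+J$. There are at most $7^{2M+J}$ such words. Every cancellation is followed by an advance, so the word determines the level of each trial and which trials are cancelled together.

\medskip\noindent{\bf Undoing an advance.} Record the color of the edge $u_{q-1}u_q$, the other color of $P_j$, and the numbers $q-s$ and $q-i$ in $[K]$. There are at most $K^4$ possibilities. Starting at the cursor $u_q$, follow the two colors back to the end $u_0$ of the path. This reveals $q$, and hence $s$ and the random choice $i$. Now undo the flips in reverse order. The flip that started at $u_{q'}$, for $q'=q-1,\dots,s+1$, used the two colors that it left as the marks of $u_{q'-1}$ and $u_{q'}$.

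\medskip\noindent{\bf Undoing a finish.} Record $a,b,c$ and the second color of $F$, repeating $c$ if $F$ had no edge. There are at most $K^4$ possibilities. The $(a,b)$-path from the cursor $u_0$ ends at $u_{q-1}$, and the edge of color $c$ there leads to $u_q$. The former color of this edge is the one of $a,b$ missing at $u_{q-1}$. So both flips can be undone, and the previous cursor $u_q$ is known.

\medskip\noindent{\bf Undoing a cancellation.} The state has not changed, so only the previous cursor $u_q$ is needed. For (R3), record it directly, with $n$ possibilities. For (R1) and (R2), record a vertex $v$ in which the inspected set meets $W$ or $P_h$. The set $W$ is in the global data, and $P_h$ is known from undoing the advance that followed. So there are at most $|W|$ or $2N_h$ choices for $v$, respectively. The vertex $u_q$ equals $v$, is adjacent to $v$, or is an end of a two-colored path component through $v$. This leaves at most $1+K+2\binom K2\le2K^2$ choices.

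\medskip
These records determine the run. Fix the global data, which also fixes the number $N_j$ for every trial. The total probability of the corresponding runs is at most the product of the above numbers of possibilities, divided by the product of the numbers $N_j$. We group the factors as follows.
\begin{itemize}
\item A trial still in progress at the end contributes $K^4/N_j\le1/C$.
\item A successful trial contributes $K^8/N_j$. This is at most $1/C$ for $j\ge2$, and at most $K^2/C$ for $j=1$. The latter case occurs at most $J$ times.
\item A group of $\ell$ trials cancelled by (R1) contributes at most
\[
\frac{2K^2|W|\cdot K^{4\ell}}{N_1N^{\ell-1}}\le2C^{-\ell}.
\]
\item A group of $\ell$ trials cancelled by (R2) has $\ell\ge2$, and contributes at most
\[
\frac{4K^2N_h\cdot K^{4\ell}}{N_hN^{\ell-1}}=4K^{12-6\ell}C^{1-\ell}\le4C^{1-\ell}.
\]
\item A group of $D$ trials cancelled by (R3) contributes at most $nC^{-D}\le(2/C)^D$.
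\end{itemize}
Since $C=2^{16}$, a group of $\ell$ trials contributes at most $2^{-7\ell}$ in every case, apart from a total factor $K^{2J}$. Summing over the global data, the probability that at least $M$ trials are started is at most
\[
2^{O(UK^9\log K)}\cdot7^{2M+J}\cdot K^{2J}\cdot2^{-7M}\le2^{O(UK^9\log K)-M}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cost}]
Part (a) is in Lemma~\ref{correct}. By Lemma~\ref{entropy}, the number of trials is $O(UK^9\log K)$ in expectation and with probability at least $1-2^{-U}$. Each costs $O(K^{11})$. By Theorem~\ref{tech} and Lemma~\ref{correct}, all other work costs $O(UK^{15})$. This proves (c). For (b), apply the same encoding to a single use of Theorem~\ref{tech}. Only the number of possible final states and cursors changes, and it does not depend on $M$. So the probability of $M$ trials tends to zero as $M\to\infty$.
\end{proof}

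\section{Conclusion}

Leaving the coloring unchanged always satisfies (T1) and (T2). With this choice of tracing, Sections~\ref{sec:cores}--\ref{sec:elem} form a self-contained proof of the Goldberg--Seymour theorem. They then give a deterministic algorithm with $O(\D^4)$ operations per edge and running time $O(m(n+\D)\D^4)$, so the bound of~\cite{Jing} is improved in every range of the parameters.

Theorem~\ref{local} also has a distributed consequence. Let $\rho$ be its distance bound, and suppose that $n$, $\D$ and an integer $k\ge\max\{\D+1,\Gamma\}$ are known to all vertices. Rozho\v{n} and Ghaffari~\cite{RG} partition the vertices of any graph, deterministically and in $(\log n)^{O(1)}$ rounds of the LOCAL model, into $O(\log n)$ classes whose components have diameter $O(\log n)$. Apply this to the power $G^{2\rho+4}$ and treat the classes in turn. Each component colors its incident edges by Theorem~\ref{local}, and different components of a class are too far apart to interfere. This finds a $k$-edge-coloring deterministically in $\D^{13}(\log n)^{O(1)}$ rounds.

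The dependence on $m$ in Theorem~\ref{main} is optimal, but the dependence on $\D$ is far from it, and we have not tried to minimize the exponent. For simple graphs, Vizing's bound can be attained in near-linear time for every $\D$~\cite{Assadi}. We have not proved the corresponding statement for multigraphs: it remains open whether $\max\{\D+1,\Gamma\}$ colors can always be attained in time $m(\log m)^{O(1)}$. We also do not know whether Theorem~\ref{main} holds for a deterministic algorithm.

\end{document}
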